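# A volume growth gap for ancient solutions to Kähler-Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complete ancient solution to Kähler-Ricci flow with nonnegative Ricci curvature is either Ricci-flat or has volume growth $O(r^{n-\delta})$. Here $n$ is the real dimension and $\delta=\delta(n)>0$. No upper curvature bound and no noncollapsing is assumed. This strengthens Ni's theorem that a non-flat ancient solution with bounded nonnegative bisectional curvature has asymptotic volume ratio zero. The result follows from a local bound for the scalar curvature by a fixed power of the reciprocal volume ratio. One ingredient is an $\varepsilon$-regularity theorem that holds in the collapsed case. The same results hold for Ricci flows with nonnegative sectional curvature.

## §0 Introduction

Let $M$ be a connected complex manifold of dimension $m$, and put $n=2m$. In terms of the underlying Riemannian metrics, and up to a constant change of the time scale, the Kähler-Ricci flow is
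$$\frac{\partial}{\partial t}g=-2\,\mathrm{Ric}. \tag{0.1}$$
A solution is *complete* if every time slice is complete. We write $R$ for the scalar curvature and $V_g(x,r)$ for the volume of the ball $B_g(x,r)$. The volume ratio is
$$\Theta_g(x,r)=\frac{V_g(x,r)}{\omega_nr^n},$$
where $\omega_n$ is the volume of the Euclidean unit ball. If $\mathrm{Ric}\ge0$, then $\Theta_g\le1$ and $\Theta_g$ is nonincreasing in $r$. Its limit as $r\to\infty$ is the asymptotic volume ratio.

The study of ancient solutions rests on the following result. It is due to Perelman [P, 11.4] in the Riemannian case and to Ni [N1, Theorem 2] in the Kähler case.

**Theorem 1 (Perelman, Ni).** *A complete non-flat ancient solution has asymptotic volume ratio zero if it is a Ricci flow with bounded nonnegative curvature operator, or a Kähler-Ricci flow with bounded nonnegative bisectional curvature.*

Later work has weakened the hypotheses. Cabezas-Rivas and Wilking [CW] allowed unbounded nonnegative complex sectional curvature. Li and Ni [LN] treated nonnegative orthogonal bisectional curvature. Under $\mathrm{Ric}\ge0$ alone, Carrillo and Ni [CaN] proved the vanishing for non-flat shrinking solitons.

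The closest work to ours is that of Deng, Wang and Zhang [DWZ, Theorem 1.4]. They consider ancient Ricci flows with $\mathrm{Ric}\ge0$, bounded Nash entropy and bounded curvature on compact time intervals. They show that either the asymptotic volume ratio vanishes, or every tangent flow at infinity is a Ricci-flat cone.

In these results on general ancient solutions the conclusion is $V(x,r)=o(r^n)$. This leaves room for growth such as $r^n/\log r$ or $r^{n-\epsilon}$. Blow-downs of such a solution collapse, so the compactness theory of noncollapsed flows does not apply to them. Our main result excludes this range of growth, assuming only $\mathrm{Ric}\ge0$.

**Theorem 2.** *There are constants $p=p(n)\ge2$ and $C=C(n)$ with the following properties. Let $(M,g(t))$ be a complete solution to Kähler-Ricci flow with $\mathrm{Ric}\ge0$, and put $\delta=2/p$.*

*(i) If the solution is defined on $[t-r^2,t]$, then for every $x\in M$,*
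$$r^2R(x,t)\le C\,\Theta_{g(t)}(x,r)^{-p}. \tag{0.2}$$

*(ii) If the solution is ancient, then for all $x$, $t$ and $r$,*
$$R(x,t)^{\delta/2}\,V_{g(t)}(x,r)\le C\,r^{n-\delta}. \tag{0.3}$$
*Either $g(t)$ is a static Ricci-flat metric, or every time slice has volume growth $O(r^{n-\delta})$.*

A Ricci-flat metric with nonnegative bisectional curvature is flat. So Theorem 2 contains the Kähler part of Theorem 1.

The gap is special to solutions that are not static. Hattori [Ha] constructed complete hyperkähler four-manifolds with volume growth $r^\alpha$ for every $\alpha\in(3,4)$. Some sign condition on the curvature is also necessary, since the shrinkers of [FIK] are asymptotically conical.

The product of the cigar soliton with $\mathbb C^{m-1}$ shows that $\delta$ cannot exceed $1$. We expect that $\delta=1$ is admissible, but **we do not prove this**, and our $\delta$ is not explicit. See Remark 3.1.

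Theorem 2 has the following consequences. The case $\theta=0$ of the first is the long time existence statement of [N1, Corollary 1]. The second strengthens Cao's conjecture on steady solitons, which was proved in [N1].

**Corollary 1.** *Let $(M,g_0)$ be a complete Kähler manifold with bounded nonnegative bisectional curvature. Suppose that $V_{g_0}(x,r)\ge ar^{n-\theta}$ for all $x$ and all $r\ge1$, where $a>0$ and $0\le\theta<\delta$. Then the Kähler-Ricci flow from $g_0$ exists for all time, and*
$$tR(x,t)\le C(n,a,\theta)\,(1+t)^{\theta/(\delta-\theta)}.$$

**Corollary 2.** *A complete steady gradient Kähler-Ricci soliton with $\mathrm{Ric}\ge0$ is Ricci-flat or has volume growth $O(r^{n-\delta})$.*

The proof of Theorem 2 uses an $\varepsilon$-regularity theorem that needs no lower bound on the volume. It may be viewed as a parabolic counterpart, for $\mathrm{Ric}\ge0$, of Ni's gap theorem [N2].

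**Theorem 3.** *There are constants $\varepsilon>0$ and $C$, depending only on $n$, with the following property. Let $g$ be a complete solution to Kähler-Ricci flow on $[t-r^2,t]$ with $\mathrm{Ric}\ge0$. Put $B=B_{g(t)}(x,r)$, and suppose that*
$$\mathrm{Vol}_{g(t-r^2)}(B)\le(1+L)\,\mathrm{Vol}_{g(t)}(B),\qquad 0\le L\le\varepsilon .$$
*Then $r^2R(x,t)\le CL$.*

The Kähler condition is used only through the inequality $2|\mathrm{Ric}|^2\le R^2$. This makes suitably localized volumes convex in time, which leads to Theorem 3. The Brunn-Minkowski inequality then shows that a loss of volume cannot concentrate at the vertex of an almost volume cone, however collapsed the cone is. All but $C+C\log(1/\Theta)$ dyadic scales are almost conical, and this count gives the power in (0.2).

Several ideas are borrowed.

- Applying Brunn-Minkowski to a small set and a very large ball comes from the isoperimetric inequality of Balogh and Kristály [BK].
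- Counting non-conical scales is the quantitative differentiation of Cheeger and Naber [ChN].
- Bounding a solution of a heat equation by its mass, through a gradient estimate, follows Q. S. Zhang [Z].
- The last continuity argument is modelled on [P, 11.6].

We also use a recent integral bound for the scalar curvature of noncollapsed balls [JL, X], stated in (1.13).

## §1 Proof of Theorems 2 and 3

Throughout this section $M$ is a connected manifold of real dimension $n\ge2$. We let $g(t)$ be any complete Ricci flow on $M$ satisfying
$$\mathrm{Ric}\ge0,\qquad 2|\mathrm{Ric}|^2\le R^2. \tag{1.1}$$
For a Kähler metric with $\mathrm{Ric}\ge0$ the eigenvalues of $\mathrm{Ric}$ come in pairs. Each is therefore at most $R/2$, and (1.1) holds. The letters $C$ and $c$ denote positive constants depending only on $n$, unless we say otherwise.

We take the final time to be $0$ and use the backward time $\tau=-t\ge0$. Write $g_\tau$ for the metric at time $-\tau$. Its distance, balls, measure, ball volumes and volume ratios are $d_\tau$, $B_\tau$, $\mu_\tau$, $V_\tau$ and $\Theta_\tau$. **We omit the subscript on $B$, $V$ and $\Theta$ when $\tau=0$.** Since $\mathrm{Ric}\ge0$, the quantities $g_\tau$, $d_\tau$ and $\mu_\tau$ are nondecreasing in $\tau$. In particular $B_\tau(x,r)\subset B(x,r)$.

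The relative loss of volume of a ball is
$$L(x,r,T)=\frac{\mu_T(B(x,r))}{V(x,r)}-1=\frac1{V(x,r)}\int_0^T\!\!\int_{B(x,r)}R\,d\mu_\tau\,d\tau .$$
It is continuous and nondecreasing in $T$.

Put $\Box=\partial_\tau-\Delta$. We have $\partial_\tau d\mu=R\,d\mu$ and $\partial_\tau R=-\Delta R-2|\mathrm{Ric}|^2$. So for smooth $\zeta\ge0$ supported in a fixed compact set, (1.1) gives
$$\frac d{d\tau}\int\zeta\,d\mu_\tau=\int\zeta R\,d\mu_\tau+\int\Box\zeta\,d\mu_\tau, \tag{1.2}$$
$$\frac d{d\tau}\int\zeta R\,d\mu_\tau\ge\int R\,\Box\zeta\,d\mu_\tau . \tag{1.3}$$

Our test functions come from the equation $\Box u=0$. This is the backward heat equation, not the conjugate heat equation. It is well behaved without any upper curvature bound.

**Lemma 1.1.** *Let $0\le f\le1$ be smooth with compact support. There is a smooth solution $0\le u\le1$ of $\Box u=0$ with $u(\cdot,0)=f$, and it has the following properties.*

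*(a) If $u\le H$ on $B(y,\rho)\times[\tau_1,\tau]$, then*
$$|\nabla u|^2(y,\tau)\le\frac{CH^2}{\rho^2}+\min\Big\{\sup_{B(y,\rho)}|\nabla u|^2(\cdot,\tau_1),\ \frac{CH^2}{\tau-\tau_1}\Big\}.$$

*(b) If $u\le H$ on $B(y,\rho)\times[0,\tau]$ and $f=0$ on $B(y,\rho)$, then $u(y,\tau)\le2nH\tau/\rho^2$.*

*(c) If $|\nabla f|_{g_0}\le\Lambda$, then $|\nabla u|\le\Lambda$ and $|u(y,\tau)-f(y)|\le\Lambda\sqrt{2n\tau}$.*

*Proof.* We obtain $u$ as a limit of solutions of Dirichlet problems on an exhaustion of $M$.

Laplacian comparison and the monotonicity of $d_\tau$ give $\Box\, d_\tau(y,\cdot)\ge-(n-1)/d_\tau(y,\cdot)$. This may be used in the maximum principle: at a maximum occurring at time $\tau_0$, replace $d_\tau$ by $d_{\tau_0}\ge d_\tau$ for $\tau\le\tau_0$, and apply Calabi's trick. Hence $\psi=d_\tau(y,\cdot)^2+2n\tau$ is a supersolution, and $\psi\ge d_0(y,\cdot)^2$. Comparing $u$ with $H\psi/\rho^2$ on $B(y,\rho)$ proves (b).

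For (a), Bochner's formula gives
$$\Box|\nabla u|^2=-2|\nabla^2u|^2-4\,\mathrm{Ric}(\nabla u,\nabla u),\qquad \Box u^2=-2|\nabla u|^2 .$$
Let $\chi$ be a standard nonincreasing cutoff of $d_\tau(y,\cdot)/\rho$, supported in $B_\tau(y,\rho)$. Then $\Box(\chi^2|\nabla u|^2)\le C\rho^{-2}|\nabla u|^2$. As functions of $(z,\sigma)\in B(y,\rho)\times[\tau_1,\tau]$, both
$$\chi^2|\nabla u|^2+C\rho^{-2}u^2\quad\text{and}\quad(\sigma-\tau_1)\chi^2|\nabla u|^2+\big(1+C(\tau-\tau_1)\rho^{-2}\big)u^2$$
are therefore subsolutions. This proves (a).

Letting $\rho\to\infty$ in (a) gives the gradient bound in (c). Finally, for any $b>0$, comparison with a proper supersolution gives $|u-f(y)|\le\frac\Lambda2(b+\psi/b)$. Evaluate this at $y$ with $b=\sqrt{2n\tau}$. $\square$

Put $\kappa_0=1/(800n)$. Choose $f$ with $f=1$ on $B(x,r/2)$, $f=0$ outside $B(x,3r/4)$ and $|\nabla f|\le5/r$. By (c), $|u-f|\le1/4$ for $\tau\le\kappa_0r^2$. Compose $u$ with a fixed function that equals $0$ below $1/3$ and $1$ above $2/3$. For $\tau\le\kappa_0r^2$ we obtain a smooth cutoff $0\le\phi\le1$ with
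$$\phi=1\text{ on }B(x,r/2),\qquad\phi=0\text{ outside }B(x,3r/4),\qquad r|\nabla\phi|+r^2|\Box\phi|\le C. \tag{1.4}$$

**Lemma 1.2.** *There is $C_1=C_1(n)\ge4$ such that, for $T\le\kappa_0r^2$ and $0<\lambda\le1$,*
$$L(x,r/2,\lambda T)\le C_1\lambda\,L(x,r,T).$$

*Proof.* For $\lambda\ge1/2$ this follows from volume doubling. In general put $L=L(x,r,T)$, $V=V(x,r)$ and $A(\tau)=\int\phi R\,d\mu_\tau$. By (1.3) and (1.4),
$$A(\tau)\le A(\tau')+Cr^{-2}LV\qquad\text{for }\tau\le\tau'\le T.$$
Averaging over $\tau'\in[T/2,T]$ gives $A(\tau)\le CLV/T$ for $\tau\le T/2$. For $\lambda\le1/2$, integrate this over $[0,\lambda T]$ and use volume doubling. $\square$

Next we show that a small loss of volume forces a small change of distances.

**Lemma 1.3.** *For each $\eta\in(0,1)$ there is $\beta=\beta(n,\eta)>0$ with the following property. Let $E=B_\tau(x,8r)$, and suppose $(\mu_\tau-\mu_0)(E)\le\beta\mu_\tau(E)$. Then*
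$$B(x,r)\subset B_\tau(x,2r),\qquad d_\tau\le d_0+\eta r\ \text{ on }B(x,r)\times B(x,r). \tag{1.5}$$

*Proof.* Let $J=d\mu_\tau/d\mu_0\ge1$. All eigenvalues of $g_\tau$ relative to $g_0$ are at least $1$, so $|v|_{g_\tau}\le J|v|_{g_0}$ for every vector $v$. Put $F=(J-1)\mathbf 1_E$. Then $\int F\,d\mu_0\le\beta\mu_\tau(E)$.

Fix $y,z\in\overline B_\tau(x,2r)$ and let $h=\min\{d_\tau(y,\cdot),4r\}$. This function is locally constant outside $E$. For a minimizing $g_0$-geodesic $\gamma$ from $y'$ to $z'$ we thus have
$$|h(z')-h(y')|\le d_0(y',z')+\int_\gamma F .$$

Let $s=\eta r/8$, $A_1=B_\tau(y,s)$ and $A_2=B_\tau(z,s)$. Volume comparison for $g_\tau$ gives $\mu_\tau(A_i)\ge c\eta^n\mu_\tau(E)$. For small $\beta$ the same bound, with a smaller $c$, holds for $\mu_0(A_i)$. Both sets lie in $B(x,3r)$, so the segment inequality for $g_0$ [CC1, Theorem 2.11] gives
$$\int_{A_1\times A_2}\Big(\int_{\gamma_{y'z'}}F\Big)\,d\mu_0\,d\mu_0\le Cr\big(\mu_0(A_1)+\mu_0(A_2)\big)\int F\,d\mu_0 .$$
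Hence some $y'\in A_1$ and $z'\in A_2$ satisfy $\int_\gamma F\le C\beta\eta^{-n}r$. For small $\beta$ it follows that
$$d_\tau(y,z)=h(z)-h(y)\le d_0(y,z)+4s+C\beta\eta^{-n}r\le d_0(y,z)+\eta r .$$

Taking $y=x$, we see that no point of $B(x,r)$ is at $g_\tau$-distance exactly $2r$ from $x$. Since $B(x,r)$ is connected, it lies in $B_\tau(x,2r)$. This proves (1.5). $\square$

**Corollary 1.1.** *If $L(x,8r,T)$ is sufficiently small in terms of $n$ and $\eta$, then (1.5) holds for all $\tau\le T$. Moreover,*
$$V_\tau(y,s)\ge(s/4r)^n\,V(x,r)\qquad\text{for }y\in B(x,r),\ s\le r,\ \tau\le T. \tag{1.6}$$

*Proof.* Suppose that $V_\tau(x,8r)\ge\frac12V(x,r)$ for some $\tau\le T$. Then
$$(\mu_\tau-\mu_0)(B_\tau(x,8r))\le L(x,8r,T)\,V(x,8r)\le2\cdot8^nL(x,8r,T)\,V_\tau(x,8r).$$
So Lemma 1.3 applies, and (1.5) gives the better bound $V_\tau(x,8r)\ge V(x,r)$. Since $V_\tau(x,8r)$ is continuous in $\tau$, this holds on all of $[0,T]$. Finally $B_\tau(y,4r)\supset B(x,r)$, so (1.6) follows from volume comparison. $\square$

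**Proposition 1.1.** *There are $\kappa\in(0,\kappa_0]$ and $\varepsilon\in(0,1)$, depending only on $n$, such that $L(x,r,\kappa r^2)\le\varepsilon$ implies*
$$r^2R(x,0)\le C\,L(x,r,\kappa r^2).$$

*Proof.* Rescale so that $r=8$. We work on $0\le\tau\le\kappa$, and write $L=L(x,8,\kappa)$, $V=V(x,1)$ and $d=d_0(x,\cdot)$. Until $\kappa$ is fixed, $C$ and $c$ are independent of $\kappa$, while $C_\kappa$ may depend on it. For small $\varepsilon$, (1.6) holds with radius $1$, and
$$\int_0^\kappa\!\!\int_{B(x,1)}R\,d\mu_\tau\,d\tau\le CLV,\qquad\mu_\tau(B(x,1))\le2V. \tag{1.7}$$

Let $0<\lambda\le1/4$. Choose a smooth $0\le f\le1$ supported in $B(x,\lambda)$ with $\int f\,d\mu_0\ge\frac12V(x,\lambda)\ge\frac12\lambda^nV$. Let $u$ be given by Lemma 1.1, and let $\phi$ be the cutoff (1.4) for $B(x,1)$. Put
$$W=\min\{d+\sqrt\tau,\,1\},\qquad N=\sup_{M\times[0,\kappa]}W^nu,\qquad I(\tau)=\int\phi u\,d\mu_\tau .$$
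Note that $0<N\le1$.

**Claim 1.** *If $\kappa$ is small, then $NV\le C\sup_{[0,\kappa]}I$.*

Fix $K\ge2$ with $4^n\cdot8n/K^2<1/2$, and assume $(K+1)\sqrt\kappa\le1/2$. Choose $(y,\tau)$ at which $W^nu\ge N/2$.

Suppose first that $d(y)\ge\max\{K\sqrt\tau,2\lambda\}$, and put $\rho=\frac12\min\{d(y),1\}$. On $B(y,\rho)$ we have $f=0$, and $u\le N\rho^{-n}$ at all times. Also $\sqrt\tau\le2\rho/K$ and $W(y,\tau)\le4\rho$. Lemma 1.1(b) gives $W^nu\le4^n\cdot8nK^{-2}N<N/2$ at $(y,\tau)$, a contradiction. Therefore $d(y)<\max\{K\sqrt\tau,2\lambda\}$.

If $\sqrt\tau\le\lambda$, then $W(y,\tau)\le(K+1)\lambda$. Hence $NV\le C\lambda^nV\le CI(0)$.

If $\sqrt\tau>\lambda$, then $d(y)\le K\sqrt\tau$, and so $u(y,\tau)\ge cN\tau^{-n/2}$. On $M\times[\tau/2,\tau]$ we have $u\le CN\tau^{-n/2}$. Lemma 1.1(a) with $\rho\to\infty$ gives $|\nabla u|(\cdot,\tau)\le CN\tau^{-(n+1)/2}$. Thus $u(\cdot,\tau)\ge cN\tau^{-n/2}$ on a ball $B_\tau(y,c\sqrt\tau)\subset B(x,1/2)$. By (1.6) this ball has volume at least $c\tau^{n/2}V$. So $I(\tau)\ge cNV$, which proves the claim.

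Now take $\zeta=\phi u$. The function $\Box\zeta=u\,\Box\phi-2\langle\nabla\phi,\nabla u\rangle$ is supported in $\{1/2\le d\le3/4\}$. For $y$ in this annulus, $f=0$ and $u\le4^nN$ on $B(y,1/4)$. Lemma 1.1(a) with $\tau_1=0$ gives $|\nabla u|\le CN$ at $y$. Hence $|\Box\zeta|\le CN$.

Put $A(\tau)=\int\zeta R\,d\mu_\tau$. By (1.3) and (1.7),
$$A(\tau)\le A(\tau')+CNLV\qquad\text{for }\tau\le\tau'\le\kappa .$$
For $\tau'\ge\kappa/2$ we have $u\le C_\kappa N$, so $\int_{\kappa/2}^\kappa A\le C_\kappa NLV$. Averaging over $\tau'\in[\kappa/2,\kappa]$, we obtain
$$A(0)+\int_0^\kappa A\,d\tau\le C_\kappa NLV. \tag{1.8}$$
By (1.2) and (1.7), $I(\tau)\le I(0)+C_\kappa NLV+C\kappa NV$. Claim 1 then yields
$$NV\le CI(0)+(C\kappa+C_\kappa L)\,NV .$$
Fix first $\kappa$ and then $\varepsilon$ so that $C\kappa+C_\kappa\varepsilon\le1/2$. Then $NV\le CI(0)$, and (1.8) becomes
$$\int fR\,d\mu_0\le CL\int f\,d\mu_0 .$$
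Letting $\lambda\to0$ gives $R(x,0)\le CL$. $\square$

*Proof of Theorem 3.* This follows from Proposition 1.1, since $L(x,r,\kappa r^2)\le L(x,r,r^2)$. $\square$

From now on $\kappa$ and $\varepsilon$ are the constants of Proposition 1.1. A collapsed ball may lose the fraction $\varepsilon$ of its volume in a time much shorter than $r^2$, and then the proposition does not apply directly. We shall pass to a smaller scale where it does. The tool is the next lemma: on an almost volume cone, the relative loss decays no faster than the reciprocal of the radius.

**Lemma 1.4.** *Let $\Lambda\ge2$, $\gamma=\varepsilon/(24n\Lambda)$ and $D\ge s/\gamma$. Suppose that*
$$\Theta(x,s)\le(1+\gamma)\,\Theta(x,D),\qquad d_T\le d_0+\gamma D\ \text{ on }B(x,D)\times B(x,D),$$
*and that $L(x,s,T)\ge\varepsilon$. Then $L(x,\Lambda s,T)\ge\varepsilon/(4\Lambda)$.*

*Proof.* Rescale so that $s=1$. Put $b=V(x,D)^{1/n}/D$ and $w(\rho)=b^{-1}\mu_T(B(x,\rho))^{1/n}$. For $1\le\rho\le D$ we have
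$$\rho\le b^{-1}V(x,\rho)^{1/n}\le(1+\gamma)\rho .$$
Hence $w(D)\ge D$ and $w(1)\ge(1+\varepsilon)^{1/n}\ge1+\varepsilon/(2n)$.

We use the Brunn-Minkowski inequality for complete manifolds with $\mathrm{Ric}\ge0$ [CMS, St]. Let $A_0,A_1$ be nonempty compact sets, and let $Z$ be the set of points at fraction $\lambda$ along minimizing geodesics from $A_0$ to $A_1$. Then
$$\mu(Z)^{1/n}\ge(1-\lambda)\mu(A_0)^{1/n}+\lambda\mu(A_1)^{1/n}.$$
Apply this in the metric $g_T$ to compact sets exhausting $B(x,1)$ and $B(x,D)$, with
$$\lambda=\frac{\Lambda-1}{(1+2\gamma)D}\le\Lambda\gamma .$$
The geodesics in question have $g_T$-length at most $D+1+\gamma D\le(1+2\gamma)D$. Since $d_0\le d_T$, it follows that $Z\subset B(x,\Lambda)$. Therefore
$$w(\Lambda)\ge(1-\lambda)\Big(1+\frac\varepsilon{2n}\Big)+\frac{\Lambda-1}{1+2\gamma}\ge\Lambda+\frac\varepsilon{2n}-4\Lambda\gamma\ge(1+\gamma)\Big(\Lambda+\frac\varepsilon{4n}\Big).$$
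So $1+L(x,\Lambda,T)\ge\big(1+\varepsilon/(4n\Lambda)\big)^n\ge1+\varepsilon/(4\Lambda)$. $\square$

**Proposition 1.2.** *There is $p_1=p_1(n)$ with the following property. Suppose the flow is defined for $0\le\tau\le\kappa r^2$, and $L(x,r,T)\le\varepsilon$ for some $0<T\le\kappa r^2$. Then*
$$r^2R(x,0)\le C\,\Theta(x,r)^{-p_1}\Big(\frac{r^2}T\Big)^4 .$$

*Proof.* Write $v=\Theta(x,r)$ and $s_j=2^{-j}r$. Define
$$T_j=\max\{\tau\in[0,\kappa s_j^2]:L(x,s_j,\tau)\le\varepsilon\},\qquad a_j=s_j^{3/2}/T_j .$$
Then $T_0\ge T$. Lemma 1.2 gives $T_{j+1}\ge T_j/C_1$, so $a_{j+1}\le C_1a_j$.

Since the flow is smooth, $L(x,s,\kappa s^2)\to0$ as $s\to0$. So there is a first index $J$ with $T_J=\kappa s_J^2$. For $j<J$ we have $L(x,s_j,T_j)=\varepsilon$. Call an index $j$ with $0<j<J$ a *record* if $a_j>a_i$ for all $i<j$.

**Claim 2.** *There are $k$ and $\gamma>0$, depending only on $n$, such that every record $j\ge k$ satisfies $\Theta(x,s_j)>(1+\gamma)\,\Theta(x,s_{j-k})$.*

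If $j$ is a record, then $T_j\le2^{-3(j-i)/2}T_i$ for $i<j$. Lemma 1.2 at the scale $s_i$, with $i=j-l-1$, gives
$$L(x,2^ls_j,T_j)\le C_1\varepsilon\,2^{-3l/2},\qquad0\le l\le j-1. \tag{1.9}$$
Fix a power $\Lambda$ of $2$ with $C_1\Lambda^{-3/2}<1/(4\Lambda)$, and let $\gamma$ be as in Lemma 1.4.

Now choose $k$ so large that two conditions hold. First, $2^{k-4}\ge1/\gamma$. Second, $C_1\varepsilon\,2^{-3(k-1)/2}$ is small enough for Corollary 1.1 with $\eta=\gamma$. Put $D=2^{k-4}s_j$. By (1.9) with $l=k-1$, we have $d_{T_j}\le d_0+\gamma D$ on $B(x,D)\times B(x,D)$.

If the claim failed at $j$, we would have $\Theta(x,s_j)\le(1+\gamma)\Theta(x,D)$, because $D\le s_{j-k}$. Lemma 1.4 would then give $L(x,\Lambda s_j,T_j)\ge\varepsilon/(4\Lambda)$. This contradicts (1.9) with $2^l=\Lambda$, and the claim follows.

By volume comparison, the terms of the following sum are nonnegative and
$$\sum_{j\ge k}\log\frac{\Theta(x,s_j)}{\Theta(x,s_{j-k})}\le k\log\frac1v .$$
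So there are at most $C+C\log(1/v)$ records. For $j<J$, the quantity $\max_{i\le j}a_i$ increases only at records, each time by a factor of at most $C_1$. Hence, for some $p_0=p_0(n)$,
$$\kappa^{-1}s_J^{-1/2}=a_J\le Cv^{-p_0}a_0\le Cv^{-p_0}r^{3/2}/T. \tag{1.10}$$
Proposition 1.1 at the scale $s_J$ gives $R(x,0)\le Cs_J^{-2}$. Raising (1.10) to the fourth power finishes the proof, with $p_1=4p_0$. $\square$

It remains to bound $T$ from below by a power of the volume ratio. We begin with a fact about a single metric.

**Lemma 1.5.** *For each $\eta\in(0,1)$ there are positive constants $c$ and $q$, depending on $n$ and $\eta$, with the following property. Let $(M,g)$ be complete with $\mathrm{Ric}\ge0$, and let $v=\Theta(x,r)$. Then for some $s\in[cv^qr,r]$,*
$$\mu\big(\{y\in B(x,r):\Theta(y,s)<1/2\}\big)\le\eta V(x,r).$$

*Proof.* For $K\ge2$ and $s>0$, let $G(K,s)$ be the set of points $z$ with $\Theta(z,s/K)\le e^{1/K}\Theta(z,Ks)$. We first show that for each $\beta>0$ there is $K=K(n,\beta)$ such that
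$$\mu\big(G(K,s)\cap B(y,s)\big)\ge\beta V(y,s)\quad\Longrightarrow\quad\Theta(y,s)\ge1/2. \tag{1.11}$$

Otherwise there are counterexamples $(M_i,y_i)$ with $s=1$ and $K_i\to\infty$. After passing to a subsequence, they converge in the pointed measured Gromov-Hausdorff sense to $(X,y,\nu)$, with the measures normalized by $V(y_i,1)$. We may also assume that the closures of the sets $G(K_i,1)\cap B(y_i,1)$ converge to a compact set $Z$. Then $\nu(Z)\ge\beta$.

For $z\in Z$, the ratio $\nu(B(z,\rho))/\rho^n$ is independent of $\rho$. Letting $\rho\to\infty$ shows that it is also independent of $z$. So for some $b>0$,
$$\nu(B(z,\rho))=b\rho^n\qquad\text{for all }z\in Z,\ \rho>0. \tag{1.12}$$
Since $\nu(Z)>0$, the mass distribution principle gives $\mathcal H^n(Z)>0$.

We now use three results of Cheeger and Colding [CC2, Theorems 2.1, 3.1 and 5.9]. A collapsed limit has Hausdorff dimension at most $n-1$. In a noncollapsed limit, the volumes of balls converge to their $\mathcal H^n$-measures. Almost every point of such a limit is regular, and hence has density one.

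By the first result our sequence is noncollapsed. By the second, $\nu$ is a multiple of $\mathcal H^n$. Apply (1.12) at a point $z\in Z$ of density one. This gives $\mathcal H^n(B(z,\rho))=\omega_n\rho^n$ for all $\rho$. So $X$ has asymptotic volume ratio one, and $\mathcal H^n(B(y,1))\ge\omega_n$ by volume comparison. Hence $\Theta(y_i,1)\to1$, a contradiction. This proves (1.11).

Take $\beta=4^{-n}\eta/2$ and the corresponding $K$. Put $s_j=K^{1-2j}r$ and $J=\lceil2K\eta^{-1}\log(2^n/v)\rceil$. For $z\in B(x,r)$ we have $\Theta(z,r)\ge2^{-n}v$, so
$$\sum_{j=1}^J\log\frac{\Theta(z,s_j/K)}{\Theta(z,Ks_j)}\le\log\frac{2^n}v .$$
For some $j$, the mean of the $j$-th term over $B(x,r)$ is at most $\eta/(2K)$. Put $s=s_j$ and $G=G(K,s)$. Then $s\ge cv^qr$, and Chebyshev's inequality gives $\mu(B(x,r)\setminus G)\le\frac\eta2V(x,r)$.

Let $Y$ be the set of $y\in G\cap B(x,r)$ with $\Theta(y,s)<1/2$. Choose a maximal $s$-separated subset $\{y_i\}$ of $Y$. By (1.11),
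$$\mu(Y)\le\sum_i\mu\big(G\cap B(y_i,s)\big)\le2^n\beta\sum_iV(y_i,s/2)\le4^n\beta V(x,r)=\frac\eta2V(x,r).\qquad\square$$

We also need the following known estimate. *If $(M^n,g)$ is complete with $\mathrm{Ric}\ge0$ and $\Theta(y,s)\ge1/4$, then*
$$\int_{B(y,s)}R\,d\mu\le C(n)\,s^{n-2}. \tag{1.13}$$
For Kähler metrics this is due to Jiang and Liu [JL, Theorem 1.1]. For nonnegative sectional curvature, which includes the case $n=2$, it is due to Petrunin [Pe]. For general metrics with $n\ge3$ it is due to Xu [X, Theorem 1.1]. We use it only for the one volume ratio $1/4$, so the dependence of the constant on the volume plays no role.

**Proposition 1.3.** *For each $\eta\in(0,1)$ there are positive constants $c$ and $q$, depending on $n$ and $\eta$, such that $T\le c\,\Theta_T(x,r)^qr^2$ implies*
$$(\mu_T-\mu_0)(B_T(x,r))\le\eta V_T(x,r).$$
*In particular $V(x,r)\ge(1-\eta)V_T(x,r)$.*

*Proof.* Apply Lemma 1.5 to $g_T$ with $\eta/2$, and let $s$ be the resulting scale. By the choice of $c$ and $q$ we can make $T/s^2$ as small as we wish in terms of $n$ and $\eta$. Let $Y$ be the set of $y\in B_T(x,r)$ with $\Theta_T(y,s)\ge1/2$.

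For $y\in Y$ put $E=B_T(y,s)$. Then $E\subset B_\tau(y,s)$ for $\tau\le T$. As $\tau$ decreases from $T$, estimate (1.13) gives $\int_ER\,d\mu_\tau\le Cs^{n-2}$ for as long as $\mu_\tau(E)\ge\frac14\omega_ns^n$. Since $\mu_T(E)\ge\frac12\omega_ns^n$ and $T/s^2$ is small, this persists down to $\tau=0$. Hence
$$(\mu_T-\mu_0)(E)\le CTs^{n-2}.$$

A maximal $s$-separated subset of $Y$, with respect to $g_T$, has at most $CV_T(x,r)/s^n$ points. The corresponding balls $E$ cover $Y$, so
$$(\mu_T-\mu_0)(Y)\le CTs^{-2}V_T(x,r)\le\frac\eta2V_T(x,r).$$
The rest of $B_T(x,r)$ has $\mu_T$-measure at most $\frac\eta2V_T(x,r)$. $\square$

*Proof of Theorem 2.* (i) Take $t=0$ and put $v=\Theta(x,r)$. Let
$$\eta=\min\Big\{\beta(n,\tfrac12),\ \frac{\varepsilon}{2\cdot8^n}\Big\},$$
with $\beta$ from Lemma 1.3. Let $q$ be the exponent of Proposition 1.3 for this $\eta$. Put $T=c_0v^qr^2$, where $c_0=c_0(n)\le\kappa$ is small.

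Suppose that $\tau\le T$ and $V_\tau(x,8r)\ge\frac12V(x,r)$. Then $\Theta_\tau(x,8r)\ge v/(2\cdot8^n)$. For small $c_0$, Proposition 1.3 applies on $[0,\tau]$ and gives
$$(\mu_\tau-\mu_0)(B_\tau(x,8r))\le\eta V_\tau(x,8r). \tag{1.14}$$
By Lemma 1.3, $B(x,r)\subset B_\tau(x,2r)$, and so $V_\tau(x,8r)\ge V(x,r)$. By continuity, (1.14) and this inclusion hold up to $\tau=T$.

By (1.14) we also have $V_T(x,8r)\le2V(x,8r)$. Therefore
$$L(x,r,T)\,V(x,r)\le\eta V_T(x,8r)\le2\cdot8^n\eta\,V(x,r)\le\varepsilon V(x,r).$$
Proposition 1.2 now gives $r^2R(x,0)\le Cv^{-p_1-4q}$. Since $v\le1$, this proves (0.2) with $p=\max\{2,p_1+4q\}$.

For later use we note the following consequence of Proposition 1.3, in the original time variable. It holds because $p\ge q$ and $\eta\le1/2$.
$$0\le t_1-t_0\le c\,\Theta_{g(t_0)}(x,r)^pr^2\quad\Longrightarrow\quad V_{g(t_1)}(x,r)\ge\tfrac12V_{g(t_0)}(x,r). \tag{1.15}$$

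(ii) For an ancient solution (0.2) holds for all $r$, and (0.3) is a rearrangement of it. If $R\equiv0$, the solution is static and Ricci-flat. Otherwise $R(x,t_1)>0$ at some point. By the strong maximum principle, $R(x,t)>0$ for $t\ge t_1$. So (0.3) gives the growth bound at these times.

Let $t_0<t_1$. For each $r$, (1.15) shows that either $V_{g(t_0)}(x,r)\le2V_{g(t_1)}(x,r)$, or
$$\Theta_{g(t_0)}(x,r)\le C(t_1-t_0)^{1/p}\,r^{-\delta}.$$
In both cases $V_{g(t_0)}(x,r)=O(r^{n-\delta})$. $\square$

## §2 Applications to Kähler-Ricci flow

The first application is an effective version of the principle that curvature is bounded at bounded distance; compare [P, 11.6] and [N1, Corollary 2.1].

**Corollary 2.1.** *Under the assumptions of Theorem 2(i),*
$$\sup_{B_{g(t)}(x,r)}R(\cdot,t)\le Cr^{-2}\,\Theta_{g(t)}(x,r)^{-p}.$$
*In particular, on each time slice of a complete ancient solution with $\mathrm{Ric}\ge0$, the scalar curvature grows at most polynomially in the distance.*

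*Proof.* For $y\in B_{g(t)}(x,r)$ we have $\Theta_{g(t)}(y,r)\ge2^{-n}\Theta_{g(t)}(x,r)$. Apply (0.2) at $y$. For the last statement, use $\Theta_{g(t)}(x,r)\ge r^{-n}\Theta_{g(t)}(x,1)$ for $r\ge1$. $\square$

*Proof of Corollary 1.* By Shi's work [Sh], there is a complete solution with nonnegative bisectional curvature, and it continues for as long as its curvature stays bounded. Nonnegative bisectional curvature gives $|\mathrm{Rm}|\le CR$. It therefore suffices to prove the stated estimate on the interval of existence.

Fix $t>0$ in that interval, and note that $2-p\theta>0$. Put $r=A(1+t)^{1/(2-p\theta)}$ with $A=A(n,a,\theta)\ge1$. We have $\Theta_{g_0}(x,r)\ge a\omega_n^{-1}r^{-\theta}$. So for large $A$, (1.15) applies between the times $0$ and $t$. Since $\sqrt t\le r$,
$$\Theta_{g(t)}(x,\sqrt t)\ge\Theta_{g(t)}(x,r)\ge\tfrac12a\omega_n^{-1}r^{-\theta}.$$
Estimate (0.2) at radius $\sqrt t$ gives $tR(x,t)\le C(n,a)\,r^{p\theta}$. Finally, $p\theta/(2-p\theta)=\theta/(\delta-\theta)$. $\square$

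*Proof of Corollary 2.* Let $f$ be the potential of the soliton. Since $R+|\nabla f|^2$ is constant and $R\ge0$, the field $\nabla f$ is bounded, and hence complete. The soliton therefore generates an eternal solution whose time slices are all isometric to it. Apply Theorem 2(ii). $\square$

## §3 Applications to Ricci flow

The arguments of §1 used only (1.1). Suppose the sectional curvature is nonnegative, and let $e$ be a unit vector. Then $R/2-\mathrm{Ric}(e,e)$ is a sum of sectional curvatures of planes orthogonal to $e$. So every Ricci eigenvalue lies in $[0,R/2]$, and (1.1) holds. We have thus proved the following, which also strengthens the Riemannian part of Theorem 1.

**Theorem 3.1.** *Theorems 2 and 3 and Corollary 2.1 hold for every complete Ricci flow satisfying (1.1), in any real dimension $n\ge2$. In particular, a complete non-flat ancient Ricci flow with nonnegative sectional curvature has volume growth $O(r^{n-\delta})$ at every time.*

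No differential Harnack inequality is needed. Under nonnegative sectional curvature, (1.13) is Petrunin's theorem, so this case does not depend on [JL] or [X].

**Remark 3.1.** We conjecture that Theorem 2 holds with $p=2$. That is, every complete ancient Kähler-Ricci flow with $\mathrm{Ric}\ge0$ should satisfy
$$R(x,t)^{1/2}\,V_{g(t)}(x,r)\le C(n)\,r^{n-1}.$$
The cigar times $\mathbb C^{m-1}$ attains this order of growth.

Our argument falls short of this for two reasons. Lemma 1.4 is available only at scales where the volume ratio is almost constant, and every other scale may cost a fixed factor. Also, the constant $K$ in Lemma 1.5 comes from a compactness argument.

We do not know whether the growth gap holds for Riemannian flows under $\mathrm{Ric}\ge0$ alone. The second inequality in (1.1) enters only through (1.3).

## References

[BK] Z. Balogh and A. Kristály, *Sharp isoperimetric and Sobolev inequalities in spaces with nonnegative Ricci curvature*, Math. Ann. 385 (2023).

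[CW] E. Cabezas-Rivas and B. Wilking, *How to produce a Ricci flow via Cheeger-Gromoll exhaustion*, J. Eur. Math. Soc. 17 (2015).

[CaN] J. Carrillo and L. Ni, *Sharp logarithmic Sobolev inequalities on gradient solitons and applications*, Comm. Anal. Geom. 17 (2009).

[CC1] J. Cheeger and T. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. 144 (1996).

[CC2] J. Cheeger and T. Colding, *On the structure of spaces with Ricci curvature bounded below. I*, J. Differential Geom. 46 (1997).

[ChN] J. Cheeger and A. Naber, *Lower bounds on Ricci curvature and quantitative behavior of singular sets*, Invent. Math. 191 (2013).

[CMS] D. Cordero-Erausquin, R. McCann and M. Schmuckenschläger, *A Riemannian interpolation inequality à la Borell, Brascamp and Lieb*, Invent. Math. 146 (2001).

[DWZ] Y. Deng, G. Wang and Y. Zhang, *Ancient Ricci flows with nonnegative Ricci curvature*, arXiv:2603.28014.

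[FIK] M. Feldman, T. Ilmanen and D. Knopf, *Rotationally symmetric shrinking and expanding gradient Kähler-Ricci solitons*, J. Differential Geom. 65 (2003).

[Ha] K. Hattori, *The volume growth of hyperkähler manifolds of type $A_\infty$*, J. Geom. Anal. 21 (2011).

[JL] W. Jiang and G. Liu, *An $L^1$ bound for Ricci curvature on Kähler manifolds*, arXiv:2610.28142.

[LN] X. Li and L. Ni, *Kähler-Ricci shrinkers and ancient solutions with nonnegative orthogonal bisectional curvature*, J. Math. Pures Appl. 138 (2020).

[N1] L. Ni, *Ancient solutions to Kähler-Ricci flow*, Math. Res. Lett. 12 (2005).

[N2] L. Ni, *An optimal gap theorem*, Invent. Math. 189 (2012).

[P] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.

[Pe] A. Petrunin, *An upper bound for the curvature integral*, St. Petersburg Math. J. 20 (2009).

[Sh] W.-X. Shi, *Ricci flow and the uniformization on complete noncompact Kähler manifolds*, J. Differential Geom. 45 (1997).

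[St] K.-T. Sturm, *On the geometry of metric measure spaces. II*, Acta Math. 196 (2006).

[X] G. Xu, *Integral of scalar curvature under volume non-collapse*, arXiv:2612.20365.

[Z] Q. S. Zhang, *Some gradient estimates for the heat equation on domains and for an equation by Perelman*, Int. Math. Res. Not. (2006).
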